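\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\def\id{\operatorname{id}}
\def\ord{\operatorname{ord}}
\def\mult{\operatorname{mult}}
\def\sm{\operatorname{sm}}
\def\divisor{\operatorname{div}}
\def\supp{\operatorname{Supp}}
\def\aut{\operatorname{Aut}}
\def\gal{\operatorname{Gal}}

\begin{document}

\title{Invariant subvarieties of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
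Consider a generically \'etale self-correspondence on a $d$-dimensional projective variety, whose iterates have bounded normalised degree.
It is shown that, unless the correspondence preserves a nonconstant rational function, its proper unramified invariant subvarieties of all dimensions are contained in finitely many of them.
In characteristic zero this yields the Zariski dense orbit conjecture for all rational maps with $\deg_{d-1}(f^n)=O(\deg_d(f^n))$, and hence for all surjective endomorphisms of varieties with rational polyhedral nef cone.
Further applications are the density of general orbits of polarised \'etale correspondences, even over $\overline{\mathbb F}_p$, and a bound on the number of isolated unramified finite orbits that depends on $d$ alone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
We work over an algebraically closed field $K$ of any characteristic, and our aim is to prove this theorem:

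\begin{theorem}
\label{main}
Suppose $\phi_1,\phi_2:\Gamma\to X$ is a self-correspondence of bounded degree on a projective variety $X$.
The following conditions are equivalent:
\begin{itemize}
\item[(1)]
The union of the proper unramified invariant subvarieties of $X$ is Zariski dense.
\item[(2)]
There are infinitely many maximal proper unramified invariant subvarieties.
\item[(3)]
Some nonconstant $g\in K(X)$ satisfies $g\phi_1=g\phi_2$.
\end{itemize}
\end{theorem}

\noindent
Let us explain the terms.
The variety $X$ is integral, of dimension $d\geq 1$, with a very ample class $A$.
A {\em self-correspondence} is a reduced projective scheme $\Gamma$ with two morphisms to $X$ that are generically \'etale on every irreducible component.
Put $e=\deg\phi_1$.
The $n$th iterate $\Gamma_n$ is the union of those components of
$$\{(\gamma_1,\dots,\gamma_n)\in\Gamma^n:\ \phi_2(\gamma_i)=\phi_1(\gamma_{i+1})\text{ for }i<n\}$$
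on which $\psi_0:=\phi_1(\gamma_1)$ is dominant.
Writing $\psi_n:=\phi_2(\gamma_n)$, we say that $\Gamma$ has {\em bounded degree} if the numbers
$$\lambda_n:=e^{-n}\,(\psi_0^*A)^{d-1}\cdot\psi_n^*A,\qquad \lambda_0:=A^d,$$
are bounded.
This does not depend on $A$.
It holds whenever $\phi_1^*A-\phi_2^*A$ is nef, for then so is $\psi_0^*A-\psi_n^*A$, and $\lambda_n\leq A^d$.
Finally, an {\em unramified invariant subvariety} is the closure of a nonempty finite set $O$ of smooth scheme-theoretic points of $X$, such that $\phi_1$ and $\phi_2$ are \'etale along $\phi_1^{-1}(O)$, such that $\phi_2(\phi_1^{-1}(O))\subseteq O$, and such that $O$ is minimal with these properties.
So it may be reducible, and it may meet the branch locus, provided that no component lies inside it.

For hypersurfaces in characteristic zero no assumption on degrees is needed.
That case is due to Cantat~\cite{cantat} for rational maps (see also~\cite{BRS}) and to Bell, Moosa and Topaz~\cite{BMT} for correspondences, and its prototype is Jouanolou's theorem on foliations~\cite{jouanolou}.
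Those proofs manufacture $g$ from relations among divisor classes, and so are confined to codimension one.
In higher codimension some assumption is unavoidable: a H\'enon map has a dense set of periodic points and no invariant function.
For birational maps of bounded degree the theorem comes down to classical results of Weil and Rosenlicht on algebraic groups.
A correspondence, or a non-invertible map, has no such group behind it.

Our first application concerns the Zariski dense orbit conjecture of Zhang~\cite{zhang}, Amerik--Campana~\cite{AC} and Medvedev--Scanlon~\cite{MS}.
It predicts that, in characteristic zero, a dominant rational self-map with no nonconstant invariant rational function has a well-defined Zariski dense orbit.
This is a theorem when $K$ is uncountable~\cite{AC,BGR}.
Over fields such as $\overline{\mathbb Q}$ the known cases include endomorphisms of projective surfaces~\cite{xie} and of semiabelian varieties~\cite{GS}, and certain maps of threefolds~\cite{MX}.
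Write $\deg_i(f)=(f^*A)^i\cdot A^{d-i}$, computed on the graph of $f$.

\begin{corollary}
\label{zdo}
Suppose $K$ has characteristic zero and $f$ is a dominant rational self-map of $X$ with $\deg_{d-1}(f^n)=O(\deg_d(f^n))$.
If $f$ preserves no nonconstant rational function, then some point of $X(K)$ has a well-defined Zariski dense orbit.
\end{corollary}

\noindent
This is proved in $\S$\ref{section-dyn}.
When $\deg_{d-1}(f^n)/\deg_d(f^n)$ tends to zero, as it does for polarised endomorphisms, the input from Theorem~\ref{main} is easy; see Remark~\ref{easy}.
The theorem is needed in the borderline case, where the last two dynamical degrees agree.
By including that case we can treat all endomorphisms of many varieties at once.

\begin{corollary}
\label{fano}
In characteristic zero, the Zariski dense orbit conjecture holds for every surjective endomorphism of a projective variety whose nef cone is rational polyhedral.
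In particular it holds for those of Fano manifolds, projective toric varieties and Mori dream spaces, in every dimension.
\end{corollary}

\begin{proof}
The linear automorphism $f^*$ permutes the extremal rays of the nef cone, so some iterate $F$ fixes each of them.
If $L_1,\dots,L_s$ are their primitive integral generators, then $F^*L_i=q_iL_i$ for positive integers $q_i$.
Hence $L=\sum L_i$ is ample and $F^*L-L$ is nef, and Corollary~\ref{zdo} applies to $F$.
If $g$ is a nonconstant invariant of~$F$, then one of the elementary symmetric functions of its finitely many $f$-translates is a nonconstant invariant of $f$.
\end{proof}

The second application holds in any characteristic.
The {\em full orbit} of a point is its class under the equivalence relation generated by $\Gamma$.

\begin{corollary}
\label{etale}
Suppose $\phi_1^*A\equiv\phi_2^*A$, and there is a smooth dense open $X_0\subseteq X$ such that $\phi_1^{-1}(X_0)=\phi_2^{-1}(X_0)$ and both maps are \'etale there.
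If $\Gamma$ preserves no nonconstant rational function, then all $K$-points in some dense open subset of $X$ have Zariski dense full orbit.
\end{corollary}

\noindent
This is proved in $\S$\ref{section-etale}.
It applies to $K=\overline{\mathbb F}_p$, over which every forward orbit of a rational map is finite.
The model for it is Chai's theorem on ordinary Hecke orbits~\cite{chai}.
Chai identifies the open set, which we do not; on the other hand we need no moduli interpretation.

When (3) fails, our proof bounds the number of maximal subvarieties in terms of $d$ and $\sup\lambda_n$.
In $\S$\ref{section-count} we show, for finite polarised correspondences on normal varieties, that at most $4^d/\binom{2d}{d}$ of them are zero-dimensional.
For $d=1$ this is the sharp bound $2$, which Bella\"iche~\cite{bellaiche} obtained in characteristic zero.
Related results on curves are in~\cite{krishnamoorthy,PS}.

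The proof of Theorem~\ref{main} plays $X$ against $X\times X$.
Given maximal invariant subvarieties $Z_1,\dots,Z_k$, choose multiplicities so that vanishing along each $Z_j$ costs a proportion $\rho$ of the available forms.
Vanishing along $Z_j\times Z_j$ then costs only $\rho^2$.
So when $k\rho^2<1$ a single form on $X\times X$ vanishes along all the $Z_j\times Z_j$.
Using the dynamics, we move it off the diagonal and restrict it.
Using the dynamics again, we cut out the $Z_j$ by forms of this kind.
B\'ezout's theorem now bounds $k\rho$, which can be close to $\sqrt k$.
The pattern of auxiliary form, zero estimate and B\'ezout is borrowed from transcendence theory; see for instance~\cite{philippon}.
Averaging divisors while tracking their multiplicities is an algebraic version of a standard device in complex dynamics; compare~\cite{DS,guedj}.

Two limitations should be stated.
We do not prove the dense orbit conjecture in general, and we do not reach unbounded subexponential degree growth, where Bell and Ghioca~\cite{BG} expect a similar finiteness for birational maps.
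Also, we say nothing about invariant subvarieties with a component in the branch locus; see Question~\ref{ramified}.

\medskip
\noindent
{\em Points are scheme-theoretic unless said otherwise. A form of degree $t$ on $X$ is a global section of $\mathcal O_X(tA)$.}

\section{Some preliminaries on orbits and multiplicities}

\noindent
Call $x\in X$ {\em good} if, at every point of $\phi_1^{-1}(x)$, both $\phi_1$ and $\phi_2$ are \'etale and take values in the smooth locus $X_{\sm}$.
The good points form a dense open set $U\subseteq X_{\sm}$, over which $\phi_1$ is finite \'etale of degree $e$.
The {\em successors} of a good point $x$ are the points of $\phi_2(\phi_1^{-1}(x))$.
Their closures have the same dimension as that of~$x$.
If taking successors repeatedly, starting from $x$, produces only good points, then the resulting set (including $x$) is the {\em orbit} of $x$.

By a {\em finite orbit} we mean a minimal nonempty finite set of good points that is closed under successors.
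The closures of the finite orbits are the unramified invariant subvarieties.
A finite orbit is {\em maximal} if its closure is maximal among the proper ones.

\begin{lemma}
\label{closure}
\begin{itemize}
\item[(a)]
If $S\subseteq U$ and $x\in U\cap\overline S$, then every successor of $x$ is in the closure of the set of successors of points of $S$.
\item[(b)]
If $w$ is a generisation of a good point $z$, then $w$ is good, and each successor of $w$ is a generisation of a successor of $z$.
\end{itemize}
\end{lemma}

\begin{proof}
Over $U$ the map $\phi_1$ is open, so $\phi_1^{-1}(x)$ lies in the closure of $\phi_1^{-1}(S)$.
It is also closed, so each point above $w$ specialises to a point above $z$.
Now apply $\phi_2$.
\end{proof}

\begin{definition}
A point is {\em free} if its orbit is defined and every point of that orbit has Zariski dense orbit.
\end{definition}

We need two supplies of free points.
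For the first, equip $X\times X$ with the self-correspondence $\id\times\phi_1,\id\times\phi_2:X\times\Gamma\to X\times X$, and with the very ample class $A_1+A_2$, where $A_i$ is the pullback of $A$ from the $i$th factor.
Its good locus is $X_{\sm}\times U$.
The following is a variant of the argument for generic orbits in~\cite{AC,BGR}.

\begin{lemma}
\label{diagonal}
If $\Gamma$ preserves no nonconstant rational function, then the generic point of the diagonal is free in $X\times X$.
\end{lemma}

\begin{proof}
Let $\Omega$ be an algebraic closure of $K(X)$.
For $y\in X(\Omega)$ generic over $K$, let $C(y)\subseteq X_\Omega$ be the closure of its orbit under $\Gamma_\Omega$.
A successor $y'$ of $y$ is again generic, so $y'=\tau y$ for some $\tau\in\aut(\Omega/K)$.
Then $\tau C(y)=C(y')\subseteq C(y)$.
The descending chain $\tau^nC(y)$ stabilises, and so $\tau C(y)=C(y)$.

Let $a$ be a coefficient in the reduced Gr\"obner basis of the homogeneous ideal of $C(y)$.
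It is fixed by $\aut(\Omega/K(y))$.
So, after raising it to a power of the characteristic if that is positive, $a=g(y)$ for some $g\in K(X)$.
It is also fixed by each $\tau$ as above, so $g(y')=g(y)$ for all successors $y'$.
That is, $g\phi_1=g\phi_2$, and therefore $a\in K$.
Hence $C(y)$ is defined over $K$.
As it contains $y$, it is all of $X_\Omega$.

Every point in the orbit of the generic point of the diagonal is good, being the image of a pair $(x,y)$ of generic points of $X(\Omega)$.
After base change to $\Omega$, the closure of its orbit contains $\{x\}\times C(y)=\{x\}\times X_\Omega$.
So that closure is $X\times X$.
\end{proof}

\begin{lemma}
\label{generise}
If $O$ is a maximal finite orbit, then every proper generisation $w$ of a point of $O$ is free.
\end{lemma}

\begin{proof}
By Lemma~\ref{closure}(b), the orbit of $w$ is defined and consists of generisations of points of $O$.
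Suppose one of its points has an orbit with closure $W\neq X$.
Then $\dim W>\dim\overline O$.
The generic points of $W$ are generisations of points of $O$, and so are good.
By Lemma~\ref{closure}(a), those of top dimension form a set that is closed under successors, and this set contains a finite orbit $O'$.
Now $\overline{O'}$ contains a point of $O$, and hence all of $O$, by Lemma~\ref{closure}(a) and the minimality of $O$.
So $\overline O\subsetneq\overline{O'}\subsetneq X$, contrary to maximality.
\end{proof}

We turn to multiplicities.
Until $\S$\ref{section-count}, a {\em divisor} is a nonnegative rational combination of prime divisors that meet $X_{\sm}$, and its degree is taken with respect to $A$.
For $x\in X_{\sm}$, write $\ord_x$ for the order function of the regular local ring $\mathcal O_{X,x}$, and $\mult_xD$ for the order of a local equation of $D$, extended linearly.
This is upper semicontinuous in $x$, and is preserved by \'etale pullback.
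We use the following theorem of Ein--Lazarsfeld--Smith~\cite{ELS} and Hochster--Huneke~\cite{HH}.

\begin{fact}
\label{symbolic}
If $I$ is a radical ideal in a polynomial ring over a field, whose minimal primes have height at most $h$, then the symbolic power $I^{(hn)}$ is contained in $I^n$ for all~$n$.
\end{fact}

\begin{lemma}
\label{project}
Suppose $\lambda$ is a positive integer, $D$ is a divisor of degree at most $\lambda$, and $S\subseteq X_{\sm}$ is finite.
\begin{itemize}
\item[(a)]
$\mult_zD\leq\lambda$ for all $z\in S$.
\item[(b)]
If $\mult_zD\geq c$ on $S$, with $c>0$ rational, then some nonzero form of degree $\lfloor d\lambda/c\rfloor$ vanishes on $S$.
\item[(c)]
Given $\xi\in X_{\sm}$, there are $b\geq1$ and a form $G$ of degree $b\lambda$ with $G(\xi)\neq0$ and $\ord_zG\geq b(\mult_zD-\mult_\xi D)$ for all $z\in S$.
\end{itemize}
\end{lemma}

\begin{proof}
Pick a closed point $y\in X_{\sm}$ in the closure of $\xi$ with $\mult_yD=\mult_\xi D$.
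Let $\pi:X\to\mathbb P^d$ be a general linear projection.
It is finite, and it is \'etale at $y$ and along~$S$.
Its centre has codimension $d+1$ and so misses the cone over $\supp D$ with vertex~$y$.
Hence no point of $\supp D$ other than $y$ lies above $\pi(y)$.

Choose $b$ with $bD$ integral, and let $H$ be a homogeneous polynomial with divisor $\pi_*(bD)$.
Then $\deg H\leq b\lambda$.
\'Etale locally on $\mathbb P^d$, the divisor $\pi_*(bD)$ is a sum of effective contributions from the points of the fibre.
So
$$\ord_{\pi(z)}H\geq b\mult_zD\ \text{ for }z\in S,\qquad \ord_{\pi(y)}H=b\mult_yD.$$
This gives (a).

For (b), arrange that $bc=dn$ for an integer $n$, and let $I$ be the homogeneous ideal of the closure of $\pi(S)$.
Then $H\in I^{(dn)}\subseteq I^n$, so $I$ has a nonzero homogeneous element of degree at most $b\lambda/n=d\lambda/c$.
Multiply it by a power of a linear form and pull it back to $X$.

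For (c), dehomogenise in an affine chart containing $\pi(y)$ and $\pi(S)$.
Some Hasse derivative of $H$ of order $b\mult_yD$ is nonzero at $\pi(y)$, and taking it lowers the order at any point by at most $b\mult_yD$.
Homogenise this derivative to degree $b\lambda$ and pull it back.
\end{proof}

Finally we record a standard form of B\'ezout's inequality.

\begin{lemma}
\label{bezout}
Suppose $\mathcal G$ is a set of forms of positive degree with common zero set $B\subseteq X$.
Suppose $z_1,\dots,z_s\in X_{\sm}$ are distinct generic points of components of $B$, all of codimension $c$, and $\ord_{z_i}G\geq a_i\deg G$ for all $G\in\mathcal G$, where $a_i\geq0$.
Then
$$\sum_ia_i^c\deg\overline{\{z_i\}}\leq A^d.$$
\end{lemma}

\begin{proof}
Passing to a finite subset and taking powers, we may assume that all members of $\mathcal G$ have the same degree $t$.
Set $Y_0=[X]$.
Given an effective cycle $Y_{l-1}$ of codimension $l-1<c$, discard the components that contain no $z_i$.
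None of the remaining ones lies in $B$.
So a general linear combination $G_l$ of $\mathcal G$ meets them properly, and we let $Y_l$ be the intersection cycle.
Then $\deg Y_c\leq t^cA^d$.
The coefficient of $\overline{\{z_i\}}$ in $Y_c$ is the multiplicity of the parameter ideal $(G_1,\dots,G_c)$ in $\mathcal O_{X,z_i}$.
This is at least $\prod_l\ord_{z_i}G_l\geq(ta_i)^c$; see~\cite[Corollary~12.4]{fulton}.
\end{proof}

\section{The principal technical statement}

\noindent
Boundedness of degree enters only through the next proposition.
It moves a form away from any free point, and what it loses along the invariant subvarieties is a factor that does not depend on them.

\begin{proposition}
\label{move}
Suppose
\begin{itemize}
\item
$\lambda$ is an integer with $\lambda_n\leq\lambda$ for all $n\geq0$,
\item
$S$ is a finite set of good points, closed under successors,
\item
$m:S\to\mathbb Q_{>0}$ takes the same value at a point as at its successors, and
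\item
$F$ is a nonzero form of positive degree with $\ord_zF\geq m(z)\deg F$ on $S$.
\end{itemize}
Then for every free point $\xi$ there is a form $G$ of positive degree such that $G(\xi)\neq0$ and
$$\ord_zG\geq\frac{m(z)}{2\lambda}\deg G\quad\text{for all }z\in S.$$
\end{proposition}

\begin{proof}
For a divisor $D$, let $TD$ be the closure in $X$ of $e^{-1}\phi_{1*}\phi_2^*D$, computed over~$U$.
The cover $\phi_1$ splits over the strict henselisation at any $x\in U$, and so
\begin{equation}
\label{mean}
\mult_xTD=\sum_{\gamma\in\phi_1^{-1}(x)}\frac{[K(\gamma):K(x)]}{e}\,\mult_{\phi_2(\gamma)}D.
\end{equation}
The weights here are at least $1/e$, and they sum to $1$.

Take $D=\divisor(F)/\deg F$, omitting any components in the singular locus.
By~(\ref{mean}), $\mult_zT^nD\geq m(z)$ for all $n$ and all $z\in S$.
Iterating~(\ref{mean}) at points of codimension one shows that $T^nD$ is the part of $e^{-n}\psi_{0*}\psi_n^*\divisor(F)/\deg F$ contributed by paths $(\gamma_1,\dots,\gamma_n)$ with every $\phi_1(\gamma_i)\in U$.
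The remaining part is effective.
So the projection formula gives $\deg T^nD\leq\lambda_n\leq\lambda$.

Set $D_n=\frac1n\sum_{i<n}T^iD$.
Fix a nonprincipal ultrafilter on $\mathbb N$ and define, for $x\in X_{\sm}$,
$$\nu(x):=\lim_n\,\mult_xD_n$$
along it.
By Lemma~\ref{project}(a), $0\leq\nu\leq\lambda$, and the multiplicities of $TD_n$ and $D_n$ differ by at most $\lambda/n$.
Hence $\nu$ is {\em harmonic}: its value at a good point is the average of its values at the successors, with the weights of~(\ref{mean}).

\begin{claim}
\label{level}
For each rational $c>0$, the set $\{\nu>c\}$ is not Zariski dense.
\end{claim}

\begin{proof}[Proof of Claim~\ref{level}]
Each finite subset lies in $\{\mult D_n>c\}$ for some $n$.
By Lemma~\ref{project}(b), a nonzero form of degree $\lfloor d\lambda/c\rfloor$ vanishes on it.
The space of forms of this degree is finite dimensional, so one nonzero form vanishes on the whole set.
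\end{proof}

\begin{claim}
\label{vanish}
$\nu(\xi)=0$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{vanish}]
Let $\Sigma$ be the orbit of $\xi$, and suppose that $c:=\sup_\Sigma\nu$ is positive.
By Claim~\ref{level}, the closure $Y$ of $\{\nu>c/2\}$ is a proper subset of $X$.
Let $\Sigma_R$ be the set of $y\in\Sigma$ such that all points reached from $y$ in at most $R$ steps lie in~$Y$.

If $y'$ is reached from $y\in\Sigma$ in at most $R$ steps, then harmonicity gives
$$c-\nu(y')\leq e^R\big(c-\nu(y)\big),$$
where $e$ is still the degree of $\phi_1$.
Choosing $y$ with $\nu(y)$ close to $c$, we see that $\Sigma_R\neq\emptyset$.
By Lemma~\ref{closure}(a) and induction on $R$, each $\Sigma_R$ is closed in the noetherian space $\Sigma$.
So this descending chain stabilises, and some $y$ lies in every $\Sigma_R$.
The orbit of $y$ is then contained in $Y$, which is impossible as $\xi$ is free.
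\end{proof}

Choose $n$ with $\mult_\xi D_n\leq\frac12\min_Sm$, and apply Lemma~\ref{project}(c) to $D_n$.
\end{proof}

\begin{remark}
\label{easy}
If $\liminf\lambda_n=0$ then there are no proper unramified invariant subvarieties.
Indeed, if $F$ vanished on one, the divisors $T^nD$ would have multiplicity bounded away from zero along it, while having arbitrarily small degree.
\end{remark}

\section{Proof of the main theorem}

\noindent
We first prove a quantitative statement.

\begin{theorem}
\label{bound}
Suppose $\Gamma$ preserves no nonconstant rational function, and $\lambda$ is an integer bounding all the $\lambda_n$.
Put $\kappa=8\binom{2d}{d}\lambda^3$.
Then the number of maximal finite orbits of codimension $c$ is at most $\big(\binom dc\kappa^c\lambda\big)^2$.
\end{theorem}

\begin{proof}
Let $O_1,\dots,O_k$ be distinct maximal finite orbits of codimension $c$.
They are pairwise disjoint.
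Set $r=d-c$ and $\delta_j=\deg\overline{O_j}$.
Choose positive rationals $m_j$ such that the numbers
$$\rho_j:=\binom dc\delta_jm_j^c\qquad\text{satisfy}\qquad\sum_j\rho_j^2<1.$$
Fix a finite linear projection $\pi:X\to\mathbb P^d$.
Let $V$ be the space of forms of degree $t$ pulled back from $\mathbb P^d$, and let $W_j\subseteq V$ consist of those with order at least $m_jt$ at every point of $O_j$.

\begin{claim}
\label{count}
$\dim(V/W_j)\leq(\rho_j+o(1))\dim V$ as $t\to\infty$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{count}]
Let $z\in O_j$, and let $Z'$ be the closure of $\pi(z)$.
It has dimension $r$ and degree at most $\deg\overline{\{z\}}$.
Choose affine coordinates $u_1,\dots,u_d$ at $\pi(z)$ such that the first $r$ of them form a separating transcendence basis of $K(Z')$.
A polynomial has order at least $\mu$ at $\pi(z)$ as soon as its Hasse derivatives in $u_{r+1},\dots,u_d$ of order less than $\mu$ vanish on $Z'$.
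There are $\binom{\mu+c-1}{c}$ such derivatives, and each imposes at most $(\deg Z'+o(1))t^r/r!$ linear conditions.
Pulling back by $\pi$ does not decrease orders.
Taking $\mu=\lceil m_jt\rceil$ and summing over $z$, we get at most $(\delta_jm_j^c+o(1))t^d/(c!\,r!)$ conditions.
On the other hand $\dim V\sim t^d/d!$.
\end{proof}

For large $t$, therefore, the natural map
$$V\otimes V\longrightarrow\bigoplus_j\,(V/W_j)\otimes(V/W_j)$$
has a nonzero element $F$ in its kernel.
This is a form of degree $t$ on $X\times X$, and it lies in $W_j\otimes V+V\otimes W_j$ for each $j$.
So it has order at least $m_jt$ on the set $S_j$ of generic points of $\overline{O_j}\times\overline{O_j}$.
The sets $S_j$ are disjoint, consist of good points, and are closed under successors for $X\times\Gamma$.

The correspondence $X\times\Gamma$ also has bounded degree, since
$$e^{-n}(A_1+\psi_0^*A)^{2d-1}\cdot(A_1+\psi_n^*A)=\binom{2d-1}{d}\lambda_0(\lambda_0+\lambda_n)\leq\binom{2d}{d}\lambda^2=:\lambda'.$$
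By Lemma~\ref{diagonal} and Proposition~\ref{move}, there is a form $G$ on $X\times X$ that does not vanish identically on the diagonal and has order at least $m_j\deg G/(2\lambda')$ on $S_j$.
Its restriction $F_1$ to the diagonal is a nonzero form on $X$ of degree $2\deg G$.
The diagonal image of $z\in O_j$ is a smooth point in the closure of $S_j$.
So, by semicontinuity,
$$\ord_zF_1\geq\frac{m_j}{4\lambda'}\deg F_1\quad\text{for all }z\in O_j.$$

Let $\mathcal G$ be the set of all forms $H$ on $X$ of positive degree such that
$$\ord_zH\geq\frac{m_j}{\kappa}\deg H\quad\text{for all $j$ and all }z\in O_j.$$
Their common zero set $B$ contains each $O_j$.
Now $\kappa=2\lambda\cdot4\lambda'$.
So Lemma~\ref{generise} and Proposition~\ref{move}, applied to $F_1$, show that $B$ contains no proper generisation of a point of any $O_j$.
The points of the $O_j$ are thus generic points of components of $B$, and Lemma~\ref{bezout} gives $\sum_j\delta_j(m_j/\kappa)^c\leq A^d\leq\lambda$.
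In other words,
$$\sum_j\rho_j\leq\binom dc\kappa^c\lambda.$$
Letting every $\rho_j$ increase to $k^{-1/2}$, we obtain $\sqrt k\leq\binom dc\kappa^c\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A strict inclusion of unramified invariant subvarieties raises the dimension.
So each proper one lies in a maximal one, and (1) implies (2).
Theorem~\ref{bound} says that (2) implies (3).

Assume (3).
For $a\in K$, let $S_a$ be the finite set of codimension one points of $X_{\sm}$ at which $g-a$ has positive order.
These sets are disjoint.
For all but finitely many~$a$, the set $S_a$ is nonempty and consists of good points, and it is then closed under successors because $g\phi_1=g\phi_2$.
Each such $S_a$ contains a finite orbit.
This gives infinitely many unramified invariant hypersurfaces, and so (1) holds.
\end{proof}

\section{An application to rational dynamics}
\label{section-dyn}

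\noindent
Here $K$ has characteristic zero.
To a dominant rational self-map $f$ we attach its graph $\Gamma_f$, with $\phi_2$ the birational projection and $\phi_1=f\phi_2$.
Successors are then {\em preimages}, and
$$\lambda_n=A^d\cdot\frac{\deg_{d-1}(f^n)}{\deg_d(f^n)}.$$
So the hypothesis of Corollary~\ref{zdo} is that $\Gamma_f$ has bounded degree.
The theorem controls subvarieties that are stable under preimages, whereas an orbit closure is stable only under images.
We bridge this gap with Hilbert's irreducibility theorem.
The $p$-adic part of the argument is due to Amerik~\cite{amerik}, building on~\cite{BGT}; see also~\cite{xie}.
We recall it first.

\begin{lemma}
\label{disc}
Suppose $K$ is the algebraic closure of a finitely generated field.
Then there are an odd prime $p$, an embedding $K\subseteq\mathbb C_p$, an iterate $F$ of $f$, and an analytic subdomain $\mathbb D\subseteq X(\mathbb C_p)$ isomorphic to the closed unit $d$-polydisc, such that:
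\begin{itemize}
\item[(a)]
all points of $\mathbb D$ have well-defined $f$-orbits;
\item[(b)]
$F$ restricts to an analytic automorphism of $\mathbb D$; and
\item[(c)]
the $F$-orbit of each point of $\mathbb D$ has irreducible Zariski closure.
\end{itemize}
\end{lemma}

\begin{proof}
Spread out over a finitely generated subring $R\subseteq K$ that is smooth over~$\mathbb Z$.
We obtain a smooth model $\mathcal X$ of $X_{\sm}$ with geometrically integral fibres, and a fibrewise dense affine open $\mathcal U\subseteq\mathcal X$ on which $f:\mathcal U\to\mathcal X$ is \'etale.
Choose a closed fibre, over $\mathbb F_q$ say, of odd characteristic $p$.

Hrushovski's theorem~\cite{hrushovski,varshavsky} says that a geometrically irreducible correspondence with dominant projections, on a geometrically irreducible $\mathbb F_q$-variety, meets the graph of every sufficiently high power of Frobenius.
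So there is $\bar x\in\mathcal U(\overline{\mathbb F}_q)$ whose image under $f$ is one of its Frobenius conjugates.
This point is periodic, and its orbit stays in $\mathcal U$.

Let $W$ be the ring of Witt vectors of $\mathbb F_q(\bar x)$.
Lifting \'etale coordinates on $R$ to algebraically independent elements, we lift $R\to\mathbb F_q$ to an embedding $R\subseteq W$.
Extend it to $K\subseteq\mathbb C_p$.
In formal coordinates $u$ at $\bar x$, the return map is given by power series over $W$ with constant terms in $pW$ and invertible linear part.
Substitute $u=pv$, and let $\mathbb D=\{|v|\leq1\}$.
The return map now reduces modulo $p$ to an affine automorphism over a finite field.
So some iterate $F$ is congruent to the identity modulo $p$.
This gives (a) and (b).

By Poonen's theorem~\cite{poonen}, if an integral analytic self-map $F$ of the unit polydisc is congruent to the identity modulo $p^c$ with $c>1/(p-1)$, then $(v,n)\mapsto F^n(v)$ extends analytically to $|v|,|n|\leq1$.
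Hence, for $x\in\mathbb D$, the ideal of regular functions on $\mathcal U_{\mathbb C_p}$ vanishing on the $F$-orbit of $x$ is the kernel of a homomorphism to the Tate algebra $\mathbb C_p\langle n\rangle$.
That algebra is an integral domain, which gives (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{zdo}]
We may assume that $K$ is the algebraic closure of a finitely generated field $k$ over which $X$ and $f$ are defined.
Take $F$ and $\mathbb D$ from Lemma~\ref{disc}.
As in the proof of Corollary~\ref{fano}, $F$ preserves no nonconstant rational function.
By Theorem~\ref{main}, all proper unramified invariant subvarieties of $\Gamma_F$ lie in a proper closed set $Y\subseteq X$.
Enlarge $Y$ so that it contains every point that is not good for $\Gamma_F$.

\begin{claim}
\label{hilbert}
After a finite extension of $k$, there is $x\in X(K)\cap\mathbb D$, outside $Y$, such that $\gal(K/k(x))$ is transitive on $F^{-1}(x)$.
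\end{claim}

\begin{proof}[Proof of Claim~\ref{hilbert}]
Choose $x_0\in X(K)\cap\mathbb D$, and a finite projection $\pi:X\to\mathbb P^d$ that is \'etale at $x_0$, with $\pi(x_0)=(a_1,\dots,a_d)\in\mathbb A^d$.
Extend $k$ so that $x_0$, $\pi$ and $Y$ are defined over it.
Over some dense open $V\subseteq\mathbb A^d\setminus\pi(Y)$, the map $\pi\phi_1:\Gamma_F\to\mathbb P^d$ is an irreducible finite \'etale cover.
Let $\mathcal H$ be the set of points of $V(k)$ whose fibre is irreducible over $k$.

Fix a large $N$, and consider the $2^d$ birational self-maps
$$s\longmapsto\big(a_1+p^Ns_1^{\pm1},\dots,a_d+p^Ns_d^{\pm1}\big)$$
of $\mathbb A^d$.
As $k$ is Hilbertian~\cite[Chapter~13]{FJ}, some $s\in(k^\times)^d$ is sent into $\mathcal H$ by all of them.
For one choice of signs we have $|s_i^{\pm1}|\leq1$ for every $i$.
So $\mathcal H$ has points arbitrarily close to $\pi(x_0)$.
By the inverse function theorem, one of them is $\pi(x)$ for some $x\in\mathbb D$, necessarily a $K$-point.
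Irreducibility of the fibre of $\pi\phi_1$ over $k$ gives the required transitivity.
\end{proof}

Let $Z$ be the closure of the $F$-orbit of $x$.
It is irreducible, and it is defined over~$k(x)$.
Let $J$ be the ideal that it defines in the Tate algebra of $\mathbb D$.
Then $F^*J\subseteq J$.
As $F^*$ is an automorphism of a noetherian ring, $F^*J=J$.
Let $x'\in\mathbb D$ be the point with $F(x')=x$; it is a $K$-point since the fibre is finite.
The schemes $F^{-1}(Z)$ and $Z$ agree analytically near $x'$, and hence agree in a Zariski neighbourhood of $x'$.
By Claim~\ref{hilbert}, they then agree near every point of $F^{-1}(x)$.

The generic point $z$ of $Z$ is good, because $x$ is.
By Lemma~\ref{closure}(b), each successor of $z$ specialises to a point of $F^{-1}(x)$.
It therefore lies in $Z$, and so equals $z$ by dimension.
Thus $Z$ is an unramified invariant subvariety.
It contains $x\notin Y$, so $Z=X$.
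\end{proof}

\begin{example}
The corollary applies to many maps that are not morphisms.
Let $\tau$ be an automorphism of a projective variety $B$ that fixes an ample numerical class $A_B$.
On $B\times\mathbb P^r$ let $f(b,y)=(\tau b,R_b(y))$, where $R$ is any endomorphism of $\mathbb P^r$ of degree $q\geq2$ over $K(B)$.
Write $H$ for the hyperplane class of $\mathbb P^r$.
By induction there is a constant $C$ such that $q^n(H+CA_B)-f^{n*}H$ is pseudoeffective for all $n$.
Since $(f^{n*}H)^{r+1}=0$, it follows that $\deg_{d-1}(f^n)=O(q^{rn})$, and $q^{rn}$ is the topological degree of $f^n$.
\end{example}

\section{An application to \'etale correspondences}
\label{section-etale}

\noindent
We return to arbitrary characteristic.
In the setting of Corollary~\ref{etale} orbit closures are automatically unramified, so no arithmetic is needed.

\begin{proof}[Proof of Corollary~\ref{etale}]
Replace $\Gamma$ by its disjoint union with its transpose.
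It still satisfies $\phi_1^*A\equiv\phi_2^*A$, so it has bounded degree, and it has the same invariant functions.
The successor relation on $X_0$ is now symmetric, every point of $X_0$ is good, and orbits in $X_0$ are full orbits.

Suppose $x\in X_0(K)$ has an orbit whose closure $W$ in $X_0$ is proper.
By Lemma~\ref{closure}(a), $W$ is closed under successors.
We claim that the finite set of generic points of $W$ is too.
Let $w=\phi_1(\gamma)$ be one of them, and let $y'\in W$ be a generisation of $y=\phi_2(\gamma)$.
By flatness, $y'=\phi_2(\gamma')$ for a generisation $\gamma'$ of $\gamma$.
Then $\phi_1(\gamma')$ is a generisation of $w$, and it lies in $W$ by symmetry.
So it equals $w$, and $y'=y$ by dimension.
This proves the claim.

By symmetry again, the set of generic points of $W$ is a union of finite orbits.
Hence $x$ lies on a proper unramified invariant subvariety.
By Theorem~\ref{main}, all of these are contained in one proper closed set.
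\end{proof}

\section{Counting finite orbits}
\label{section-count}

\noindent
For finite polarised correspondences Proposition~\ref{move} has a version without any loss.
This leads to a bound that is independent of both $X$ and $\Gamma$.

\begin{theorem}
\label{sharp}
Suppose $X$ is normal, $\phi_1$ and $\phi_2$ are finite, $\phi_1^*A-\phi_2^*A$ is nef, and $\Gamma$ preserves no nonconstant rational function.
Then at most $4^d/\binom{2d}{d}$ maximal finite orbits consist of closed points.
\end{theorem}

The bound is $2$ for curves and surfaces, and $3$ in dimensions three and four.
It is attained on $\mathbb P^1$ by $x\mapsto ax$, when $a\neq 0$ is not a root of unity.

\begin{lemma}
\label{exact}
Suppose $X$ is normal, $\phi_1$ and $\phi_2$ are finite, and $L$ is an ample $\mathbb Q$-line bundle with $\phi_1^*L-\phi_2^*L$ nef.
Let $S$ and $m$ be as in Proposition~\ref{move}.
Let $\mathcal D$ be the set of effective $\mathbb Q$-Cartier divisors $D$ such that $L-D$ is ample and $\mult_zD\geq m(z)$ on~$S$.
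If $\mathcal D$ is nonempty, then each free point is avoided by some member of $\mathcal D$.
\end{lemma}

\begin{proof}
Let $B$ be the intersection of the supports of the members of $\mathcal D$.
It is a proper closed set, so it suffices to show that $\phi_2(\gamma)\notin B$ implies $\phi_1(\gamma)\notin B$.

Let $D\in\mathcal D$ avoid $\phi_2(\gamma)$.
The class $\phi_1^*L-\phi_2^*D$ is ample, and so is $(1-\epsilon)\phi_1^*L-\phi_2^*D$ for small rational $\epsilon>0$.
Hence, for suitable $n$, there is a section $s$ of $\phi_1^*(n(1-\epsilon)L)$ that vanishes along $n\phi_2^*D$ but not at $\gamma$.
Let $s_1,\dots,s_e$ be the coefficients of its characteristic polynomial with respect to $\phi_1$.
By normality, $s_i$ is a section of $in(1-\epsilon)L$.
Since $\phi_1$ is \'etale over $S$, we have $\ord_zs_i\geq in\,m(z)$ for $z\in S$.
As $s$ satisfies its characteristic polynomial and $s(\gamma)\neq0$, some $s_i$ is nonzero at $\phi_1(\gamma)$.
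Then $\divisor(s_i)/(in)$ belongs to $\mathcal D$ and avoids $\phi_1(\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $O_1,\dots,O_k$ be such orbits.
Choose positive rationals $m_j$ for which the numbers $\rho_j:=|O_j|m_j^d/A^d$ satisfy $\sum\rho_j^2<\binom{2d}{d}$.
The forms of degree $t$ on $X\times X$ make up a space of dimension asymptotic to $(A^dt^d/d!)^2$.
Vanishing to order $m_jt$ on $O_j\times O_j$ imposes asymptotically at most $|O_j|^2(m_jt)^{2d}/(2d)!$ conditions, which is a proportion $\rho_j^2/\binom{2d}{d}$ of that dimension.
So for large $t$ some nonzero form satisfies all these conditions.

Fix a rational $\epsilon>0$.
Apply Lemmas~\ref{diagonal} and~\ref{exact} on $X\times X$, with $L=(1+\epsilon)(A_1+A_2)$, and restrict to the diagonal.
This gives an effective $\mathbb Q$-Cartier divisor $D$ on $X$, of multiplicity at least $m_j$ on $O_j$, such that $(2+2\epsilon)A-D$ is ample.
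By Lemmas~\ref{generise} and~\ref{exact}, we can choose such a $D$ avoiding any given proper generisation of a point of an $O_j$.
Adding a suitable ample divisor turns a multiple of $D$ into the divisor of a form $G$ that avoids the same point, with
$$\ord_zG\geq\frac{m_j}{2+2\epsilon}\deg G\quad\text{for all }z\in O_j.$$
Lemma~\ref{bezout} now gives $\sum\rho_j\leq(2+2\epsilon)^d$.
Let $\epsilon$ tend to zero, and let each $\rho_j^2$ increase to $\binom{2d}{d}/k$.
We find that $k\binom{2d}{d}\leq4^d$.
\end{proof}

Both Proposition~\ref{move} and Lemma~\ref{exact} use that $\phi_1$ is \'etale over $S$.
Without this, multiplicities can decay under pushforward, and our method gives nothing.

\begin{question}
\label{ramified}
Suppose $\phi_1$ and $\phi_2$ are finite, $\phi_1^*A\equiv\phi_2^*A$, and $\Gamma$ preserves no nonconstant rational function.
Can the proper closed sets $Z$ with $\phi_1^{-1}(Z)=\phi_2^{-1}(Z)$, ramified ones included, have Zariski dense union?
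\end{question}

\end{document}
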